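\documentclass[10pt,a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{set}[thm]{Setting}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\uM}{\underline{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
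\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Imag}{Im}

\title{Restrictions of unipotent ideals and branching laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the intersection of a unipotent ideal with the enveloping algebra of an arbitrary reductive subalgebra. It is induced from a unipotent ideal of a Levi subalgebra twisted by a linear family of characters, as Kirillov's restriction rule predicts. The formula extends to all ideals given by the orbit method.\\
We also prove a Harish-Chandra isomorphism for the center of the algebra of invariants. For unipotent representations of real groups we determine the Zariski closure of the infinitesimal characters in every branching law, and we show that away from the walls all constituents are induced from unipotent representations.
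\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a connected, simply connected complex semisimple Lie group. We identify its Lie algebra $\g$ with $\g^*$ by the Killing form. A {\it nilpotent cover} is a connected finite equivariant covering $\tO$ of a nilpotent orbit $\cO\subset\g$. Put $M=\Spec\C[\tO]$. Losev~\cite{Los22} attached to $\tO$ a vector space $\fP(\tO)$ and, for each $\lambda\in\fP(\tO)$, a filtered algebra $\A_\lambda$ with $\gr\A_\lambda=\C[M]$ and a homomorphism $\Phi:U(\g)\to\A_\lambda$.

\begin{de}[{\cite{LMM}}]
Write $I_\lambda(\tO)$ for the kernel of $\Phi$. The ideals $I_0(\tO)$ are called {\it unipotent}. An irreducible unitary representation of a real group is called {\it unipotent} if its annihilator is a unipotent ideal.
\end{de}

The $I_\lambda(\tO)$ are the primitive ideals produced by the orbit method. The unipotent ones are maximal, and they include the Joseph ideals and the special unipotent ideals of Arthur and Barbasch--Vogan (\cite{LMM,MM}). Zuckerman's modules $A_\fq(\lambda)$ and the representations induced from characters of parabolic subgroups are also annihilated by ideals of this form.

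Let $H\subset G$ be a connected reductive algebraic subgroup and $\pr:\g\to\h$ the orthogonal projection. Kirillov's rule predicts that the quantization of an orbit, restricted to $H$, is made up of the quantizations of the $H$-orbits in its projection. For nilpotent orbits the evidence consists mostly of explicit computations. M\"ollers--Oshima~\cite{MO} found the discrete branching laws of minimal holomorphic representations for symmetric pairs. They observed, case by case, that the summands are nearly always modules $A_\fq(\lambda)$ for maximal parabolic subalgebras. The infinitesimal characters in theta correspondences were computed by Przebinda~\cite{Prz}, Huang--Pand\v{z}i\'c--Savin~\cite{HPS} and Li~\cite{Li}. Clozel~\cite{Clo} conjectured that restriction sends representations of one Arthur type to representations of one Arthur type, and Venkatesh~\cite{Ven} studied this for $GL(n)$.

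The closest general results known to us are the following. Kitagawa~\cite{Kit} proved for arbitrary irreducible $\g$-modules that the support of the action of the center $Z(\h)$ of $U(\h)$ is a union of parallel affine subspaces modulo the Weyl group. For differential operators on a smooth $H$-variety, Knop~\cite{Kno94} determined the center of the algebra of invariants. Harris--Oshima~\cite{HO} obtained an asymptotic form of Kirillov's rule for $L^2$ of a homogeneous space.

Our aim is to prove Kirillov's rule as an exact identity of ideals, for all $\tO$, $\lambda$ and $H$, and to apply it to branching laws. Neither a symmetric pair nor discrete decomposability is assumed. Tensor products are included as the case $G\subset G\times G$.

\subsection{The restriction formula}
A general closed $H$-orbit in $M$ determines a Levi subalgebra $\fl=\fa\oplus\fr$ of $\h$ with $\fa$ central in $\fl$, and a nilpotent cover $\tO_R$ for $\fr$. In Sections~\ref{sec:formula} and \ref{sec:proofs} we prove that
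\[
I_\lambda(\tO)\cap U(\h)=\bigcap_{\nu\in\fa^*}\Ind_\fl^\h\bigl(I_{\phi(\lambda)}(\tO_R)\otimes\nu\bigr),
\]
where $\phi$ is a linear map. In particular, unipotent ideals go to unipotent ideals. The formula locates the affine subspace in Kitagawa's theorem, and it describes the whole ideal as well as its intersection with $Z(\h)$. The main tool is Losev's decomposition of a quantization along a slice (\cite{Los10}).

\subsection{The Harish-Chandra isomorphism}
In Section~\ref{sec:HC} we show that the center of $\A_\lambda^H$ is isomorphic to $\C[\fa^*]^{W_M}$ for a finite group $W_M$. This is the analogue of Knop's theorem for nilpotent covers. It applies, for example, to the Weyl algebra of any symplectic representation of $H$. The commutative counterpart is due to Knop~\cite{Kno07} and Losev~\cite{Los09}, and we use it in the proof.

\subsection{Branching laws}
In Section~\ref{sec:branch} we restrict a unipotent representation of a real group to a reductive subgroup. We prove that
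\begin{itemize}
\item the infinitesimal characters of the constituents, discrete or continuous, form a Zariski dense subset of $\gamma+\fa^*$ modulo the Weyl group, where $\gamma$ is the infinitesimal character of $I_0(\tO_R)$;
\item outside an explicit neighborhood of the root hyperplanes, every constituent is obtained from a unipotent representation with Lie algebra $\fl$ by cohomological and real parabolic induction.
\end{itemize}
This two-step induction is also the way in which Arthur packets are built from unipotent ones (\cite{AIMV}). For minimal representations it gives a uniform reason for the observation in \cite{MO}. It does not give the full real analogue of Clozel's conjecture, see Remark~\ref{rem:limits}.

\section{Preliminaries}\label{sec:pre}

A {\it formal quantization} of a commutative algebra or a variety is a flat and complete deformation over $\C[[\hbar]]$. Gradings take values in $\frac12\mathbb{Z}$, with $\deg\hbar=1$. We write $U_\hbar(\g)$ for the Rees algebra of $U(\g)$. For a symplectic vector space $V$ we write $\bA_\hbar(V)$ for the homogenized Weyl algebra and $\omega_V:\mathfrak{sp}(V)\to\bA_\hbar(V)$ for the map given by symmetrized quadratic elements. Dropping the subscript $\hbar$ means setting $\hbar=1$. Reduction modulo $\hbar$ is denoted by a bar.

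\subsection{Quantizations of nilpotent covers}

\begin{thm}[{\cite{BeKa,Los12}, \cite[\S\S2--3]{Los22}}]\label{thm:quant}
Let $X$ be a conical symplectic singularity, $Y\to X$ a projective crepant birational morphism with $Y$ terminal, and $Z$ the smooth locus of $Y$.
\begin{enumerate}
\item The graded formal quantizations $\D_\lambda$ of $Z$ are classified by their periods $\lambda\in H^2(Z,\C)$.
\item The span $\A_{\lambda,\hbar}$ of the homogeneous global sections of $\D_\lambda$ is a flat graded deformation of $\C[X]$. These algebras are the specializations of one flat graded deformation over $\C[H^2(Z,\C)][\hbar]$.
\item The algebra $\A_{0,\hbar}$ has a graded anti-involution $\dagger$ which is the identity modulo $\hbar$ and satisfies $\hbar^\dagger=-\hbar$.
\end{enumerate}
\end{thm}

In \cite{Los22} the variety $Y$ is $\mathbb{Q}$-factorial. Passing to a small $\mathbb{Q}$-factorialization changes $Z$ only in codimension at least two, so it affects neither $H^2(Z,\C)$ nor $\A_{\lambda,\hbar}$.

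The theorem applies to $M=\Spec\C[\tO]$, also when $\g$ is only reductive. The moment map lifts to a graded homomorphism $\Phi:U_\hbar(\g)\to\A_{\lambda,\hbar}$. The lift is unique on $[\g,\g]$, and on the center $\mathfrak{z}(\g)$ it is $\hbar$ times an arbitrary character. We put $\fP(\tO)=H^2(Z,\C)\oplus\mathfrak{z}(\g)^*$. For semisimple $\g$, uniqueness shows that $\dagger$ fixes $\Phi(\g)$ pointwise.

\subsection{Local properties of quantizations}
Let $\B$ be the completion at a closed point of a formal quantization of an affine variety, and $\fm$ its maximal ideal. The Hamiltonian vectors at this point form a symplectic vector space $T'$, which is a quotient of $\fm$. Suppose that a connected reductive group $R$ acts on $\B$, and that $x\in\fr$ acts by $\hbar^{-1}\ad\Phi(x)$ for a comoment map $\Phi$.

\begin{de}
Let $V\subset T'$ be an $R$-stable symplectic subspace. A {\it Darboux lift} of $V$ is an equivariant section $j:V\to\fm$ with $[jv,jw]=\hbar\,\omega(v,w)$.
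\end{de}

A Darboux lift identifies $\B$ with the completed tensor product of $\bA_\hbar(V)$ and the centralizer $\B'$ of $j(V)$. The map $\Phi-\omega_V$ is then a comoment map for $\B'$.

\begin{lem}\label{lem:darboux}
\begin{enumerate}
\item Every equivariant section $V\to\fm$ can be corrected to a Darboux lift without changing the ideal which it generates modulo $\hbar$. This can be done equivariantly for an additional torus that commutes with $R$ and rescales $\hbar$.
\item Any two Darboux lifts of $V$ are conjugate under an automorphism of $\B$ which fixes $\hbar$ and $\Phi(\fr)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the quantum Darboux--Weinstein theorem, see \cite[\S3]{Los10} and \cite[\S3]{Los17}. For (2) we extend both lifts to Darboux lifts $j,j'$ of $T'$. Filter $\B$ by giving $j(T')$ degree $1$ and the maximal ideal of its centralizer degree $2$. Then $\hbar^{-1}[F^k,F^l]\subset F^{k+l-2}$ and $j'-j\in F^2$. If $j'-j\in F^k$, the commutation relations say that its leading term is a closed $1$-form on $T'$. Hence it equals $\hbar^{-1}[a,j(\cdot)]$ modulo $F^{k+1}$ for an $R$-invariant $a\in F^{k+1}$. The automorphism $\exp(\hbar^{-1}\ad a)$ fixes $\Phi(\fr)$ and improves the agreement by one order. The product of these automorphisms converges.
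\end{proof}

The next lemma is standard. It holds because restriction along an \'etale map $\bar B\subset\bar B'$ is an isomorphism on Hochschild cohomology with coefficients in any $\bar B'$-module.

\begin{lem}\label{lem:etale}
Let $B$ be a formal quantization of a finitely generated algebra $\bar B$, and let $\bar B\subset\bar B'$ be \'etale. Then this inclusion lifts to a homomorphism $B\to B'$ of formal quantizations. Every such lift has the following property. If $B\to Q$ is a homomorphism of formal quantizations, then each extension of $\bar B\to\bar Q$ to $\bar B'$ lifts uniquely to an extension $B'\to Q$.
\end{lem}

\subsection{Induced ideals}
Let $\fp=\fl+\fu$ be a parabolic subalgebra of $\h$ with opposite nilradical $\fu^-$, and put $V=T^*\fu^-$. The action of $\h$ on half-densities on the big cell of $H/P$, with values in an $\fl$-module, gives Conze's $L$-equivariant homomorphism (\cite{Con})
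\begin{equation}\label{eq:conze}
\iota:U_\hbar(\h)\to\bA_\hbar(V)\otimes U_\hbar(\fl).
\end{equation}
We have $\iota(x)=\omega_V(x)+x$ for $x\in\fl$. On $Z(\h)$ it is the inclusion $\C[\ft^*]^W\subset\C[\ft^*]^{W_L}$, where $\ft\subset\fl$ is a Cartan subalgebra and $W$, $W_L$ are the Weyl groups of $\h$, $\fl$. Modulo $\hbar$ it corresponds to the action map $U^-\times\fp\to\h$. For an ideal $J\subset U(\fl)$ we put
\[
\Ind_\fl^\h J=\iota^{-1}(\bA(V)\otimes J)\subset U(\h).
\]
If $J$ is the ideal of a quantized nilpotent cover, so is $\Ind_\fl^\h J$, and it does not depend on the choice of $\fp$ (\cite[\S7]{LMM}).

\section{The restriction formula}\label{sec:formula}

We first describe the data which enter the formula.

\begin{set}\label{set:m}
Let $\mu:M\to\h$ be the moment map for $H$. Among the points of $M$ with closed $H$-orbit, choose $m$ such that $\dim Hm+\dim Gm$ is maximal. Write $R$ for the identity component of the reductive group $H_m$, and put $\xi=\mu(m)$ and $T=\g\cdot m$. Let $e\in\g$ be the image of $m$, and $S$ the Slodowy slice of an $\mathfrak{sl}_2$-triple which contains $e$ and is centralized by $H_m$. Let $\uM$ be the connected component of the preimage of $S$ in $M$ which contains $m$. With the Kazhdan action, $\uM$ is a conical symplectic singularity with vertex $m$.
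\end{set}

\begin{prop}\label{prop:classical}
The point $m$ can be chosen so that the following holds.
\begin{enumerate}
\item The element $\xi$ is semisimple, and its centralizer in $\h$ is an orthogonal sum $\fl=\fa\oplus\fr$, where $\fa$ is central in $\fl$ and contains $\xi$. We can take $\xi$ outside any given proper closed subset of $\fa$.
\item Put $V=(\h\cap\fl^\perp)\cdot m\subset T$, and let $N$ be the sum of the nontrivial irreducible $R$-submodules of $V^\perp\subset T$. Then $X=N\times\uM$ is isomorphic to $\Spec\C[\tO_R]$ for a cover $\tO_R$ of a nilpotent orbit $\cO_R\subset\fr$.
\end{enumerate}
\end{prop}

This is a form of the local structure theory of Knop and Losev (\cite{Kno07,Los09}). We include a proof since we need this particular description of $\tO_R$.

For an ideal $I\subset U(\fr)$ and $\nu\in\fa^*$, write $I\otimes\nu$ for the ideal of $U(\fl)$ generated by $I$ and the elements $x-\nu(x)$, $x\in\fa$.

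\begin{thm}\label{thm:main}
There is a linear map $\phi:\fP(\tO)\to\fP(\tO_R)$ with the following properties. Let $\lambda\in\fP(\tO)$, and put $K=I_\lambda(\tO)\cap U(\h)$ and $J_\nu=I_{\phi(\lambda)}(\tO_R)\otimes\nu$.
\begin{enumerate}
\item The sets $\pr(\cO)$ and $H\cdot(\fa+\cO_R)$ have the same closure.
\item We have $K=\bigcap_{\nu\in\fa^*}\Ind_\fl^\h J_\nu$.
\item The associated variety of $K$ is the closure of $\pr(\cO)$.
\item Every primitive ideal of $U(\h)$ containing $K$ contains some $\Ind_\fl^\h J_\nu$.
\end{enumerate}
\end{thm}

By (1), the space $\fa$ and the orbit $\cO_R$ can be read off from the Jordan decomposition of a general element of $\pr(\cO)$. We write $\gamma\in\ft^*$ for the infinitesimal character of $I_{\phi(\lambda)}(\tO_R)$, extended by zero on $\fa$. Then $\Ind_\fl^\h J_\nu$ has infinitesimal character $\gamma+\nu$. If $\cO_R=0$ and $\lambda=0$, then $\gamma=\rho_\fl$.

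\section{Proofs for the restriction formula}\label{sec:proofs}

\subsection{The general closed orbit}\label{subsec:closed}

\begin{proof}[Proof of Proposition~\ref{prop:classical}]
Let $E\simeq T/\h m$ be an $H_m$-stable complement of $\h+\g_e$ in $\g$. Choose a smooth affine locally closed subvariety $D\subset G$ through $1$ with tangent space $E$, stable under conjugation by $H_m$, and with an equivariant \'etale map to $E$. The action map
\begin{equation}\label{eq:luna}
H\times^{H_m}(D\times\uM)\to M
\end{equation}
is \'etale at the base point, since it is a base change of the corresponding map to $\g$. By Luna's fundamental lemma (\cite{Lun}) it is strongly \'etale on a saturated neighborhood. Hence a closed $R$-orbit of a point $(v,y)\in E\times\uM$ near $(0,m)$ gives a closed $H$-orbit of dimension $\dim Hm+\dim R(v,y)$ inside $Gy$. For $y\neq m$ we have $\dim Gy>\dim Gm$. The choice of $m$ therefore forces $v\in E^R$ and $y=m$. As $E\times\uM$ is a cone, we get
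\begin{equation}\label{eq:noinv}
\C[E_1\times\uM]^R=\C,
\end{equation}
where $E_1$ is the sum of the nontrivial irreducible submodules of $E$. We also see that a general point of the component $\Sigma$ of $(Gm)^R$ through $m$ satisfies the conditions of Setting~\ref{set:m} with the same group $R$. Such points represent a dense subset of $M\git H$.

Put $\mathfrak{c}=\h^R\cap\fr^\perp$. This is a reductive subalgebra. Nilpotent elements of $\g^R$ are orthogonal to $\fr$, so $\mu(\Sigma)\subset\mathfrak{c}$. The image of $d\mu:T\to\h$ is $\h\cap\fr^\perp$, so $\Sigma\to\mathfrak{c}$ is dominant. We can thus choose $m$ such that $\xi$ is a general element of a Cartan subalgebra $\fa$ of $\mathfrak{c}$. Then $\fl=\h_\xi$ is the centralizer of $\fa$.

The subspace $\fl m\simeq\fl/\fr$ lies in $(\h m)^\perp\simeq E^*$. It is an orthogonal $R$-module, so $R$ acts trivially on it by \eqref{eq:noinv}. Hence $\fl\cap\fr^\perp=\fl\cap\mathfrak{c}=\fa$, which proves (1).

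The space $V$ is symplectic and $E\simeq V^\perp/\fa m$. Therefore $N\simeq E_1$ and $\C[X]^R=\C$. It follows that the image of the moment map $\mu_R:X\to\fr$ consists of nilpotent elements. Let $\cO_R$ be its dense orbit. At a general point $x$, the map $d\mu_R$ identifies the tangent space $\fr x$ with that of $\cO_R$, and we have a symplectic decomposition
\[
T_xX=\fr x\oplus\ker d\mu_R.
\]
We claim that the second summand is zero.

By the Hilbert--Mumford criterion, there is a one-parameter subgroup of $R$ which contracts an irreducible subvariety $X^+$ with $RX^+$ dense in $X$ to the vertex. The image of $X^+$ in $N$ lies in an isotropic subspace. Its images in $\g$ and in $\fr$ lie in nilradicals of Borel subalgebras, and these meet nilpotent orbits in isotropic subvarieties (\cite[Theorem 3.3.7]{CG}). So for general $x\in X^+$ both $T_xX^+$ and its projection to $\fr x$ are isotropic. Then its projection to $\ker d\mu_R$ is isotropic as well. But this projection is surjective, since $T_xX^++\fr x=T_xX$. This proves the claim.

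Thus $X$ has a dense orbit $\tO_R$ which covers $\cO_R$. The algebra $\C[\tO_R]$ is finite over $\C[\overline{\cO}_R]$ and $X$ is normal, so $\C[X]=\C[\tO_R]$.
\end{proof}

We grade $\C[X]$ by the Kazhdan action on $\uM$ and by giving $N^*$ degree $\frac12$. This grading is $R$-invariant and $\mu_R$ has degree one, so it is the standard grading of $\C[\tO_R]$.

\subsection{The quantized slice}
Let $\B$ be the completion of $\A_{\lambda,\hbar}$ at $m$. Since $M$ is irreducible, $\A_{\lambda,\hbar}$ embeds into $\B$.

\begin{lem}\label{lem:slice}
There is a linear map $\phi:\fP(\tO)\to\fP(\tO_R)$ such that, for every Darboux lift of $V$, the homomorphism $\Phi-\omega_V:U_\hbar(\fr)\to\B$ has the same kernel as the comoment map of the quantization of $X$ with parameter $\phi(\lambda)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:darboux}\,(2) it suffices to treat one lift. Choose a Darboux lift of $T$ in the completion of $U_\hbar(\g)$ at $e$ which is homogeneous for the Kazhdan action and generates the ideal of $S$ modulo $\hbar$. As $\C[S]$ is positively graded, this lift lies in the completion of $U_\hbar(\g)$ along $S$.

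Let $Y\to M$ be a $\mathbb{Q}$-factorial terminalization with smooth locus $Z$. Write $\underline{Y}$ and $\underline{Z}$ for the preimages of $\uM$. The action map $G\times\underline{Y}\to Y$ is smooth. Hence $\underline{Y}\to\uM$ satisfies the assumptions of Theorem~\ref{thm:quant}, and $\underline{Z}$ is the smooth locus of $\underline{Y}$. The completion of $\D_\lambda$ along $\underline{Z}$ is the completed tensor product of $\bA_\hbar(T)$ and its centralizer $\underline{\D}$. The latter is a graded formal quantization of $\underline{Z}$.

Recall from \cite[\S4]{BeKa} that a quantization defines a torsor of formal trivializations. Its period is the obstruction to lifting this torsor along the central extension
\[
0\to\C[[\hbar]]\to\hbar^{-1}\widehat{\bA}_\hbar\to\operatorname{Der}\widehat{\bA}_\hbar\to0,
\]
where $\widehat{\bA}_\hbar$ is the formal Weyl algebra. The torsor of $\D_\lambda$, pulled back to $\underline{Z}$, is induced from that of $\underline{\D}$ by tensoring with $\bA_\hbar(T)$. This operation respects the central extensions. So the period of $\underline{\D}$ is $\lambda|_{\underline{Z}}$.

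Similarly $\B$ is the completed tensor product of $\bA_\hbar(T)$ and its centralizer. The span $\underline{\A}$ of the homogeneous elements of this centralizer is a flat deformation of $\C[\uM]$. It maps to the homogeneous global sections of $\underline{\D}$, and this map is an isomorphism because it is one modulo $\hbar$. Therefore $\bA_\hbar(N)\otimes\underline{\A}$ is the quantization of $X$ with period $\lambda|_{\underline{Z}}$. Restrict the lift from $T$ to $V$. Then
\[
\Phi-\omega_V=\omega_N+(\Phi-\omega_T)
\]
is a graded comoment map from $U_\hbar(\fr)$ to this subalgebra of $\B$.

It remains to consider the center of $\fr$. For $x\in\mathfrak{z}(\fr)$ the classical moment vanishes on $X$, so $\Phi(x)-\omega_V(x)=\hbar\chi_\lambda(x)$ for a scalar $\chi_\lambda(x)$. Perform the same construction for the family in Theorem~\ref{thm:quant}\,(2). Since $\Phi(x)-\omega_V(x)$ has degree one, $\chi_\lambda(x)$ is an affine function of $\lambda$. For $\lambda=0$, the anti-involution $\dagger$ sends a Darboux lift to a Darboux lift and fixes $\Phi(x)$. By Lemma~\ref{lem:darboux}\,(2) the scalar does not depend on the lift, so $\hbar\chi_0(x)=-\hbar\chi_0(x)$. Hence $\phi(\lambda)=(\lambda|_{\underline{Z}},\chi_\lambda)$ is linear.
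\end{proof}

\subsection{The kernel}\label{subsec:kernel}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $U^-\times\fp\to\h$ is \'etale at $(1,\xi)$. So \eqref{eq:conze} becomes an isomorphism after completing at $(1,\xi)$ and $\xi$. Consequently $\Phi|_{U_\hbar(\h)}$ factors as
\begin{equation}\label{eq:factor}
U_\hbar(\h)\xrightarrow{\ \iota\ }\bA_\hbar(V)\otimes U_\hbar(\fl)\longrightarrow\B,
\end{equation}
and the second map takes values in the closure of $\Phi(U_\hbar(\h))$. Here we identify $T^*\fu^-$ with $V\subset T$ by taking Hamiltonian vectors at $m$. On $V$ the second map is a Darboux lift. On $\fl$ it is $\Phi'=\Phi-\omega_V$, with values in the centralizer $\B'$. Its kernel is therefore $\bA_\hbar(V)\otimes\ker\Phi'$.

Let $x_1,\dots,x_r$ be a basis of $\fa$. The derivations $\partial_i=\hbar^{-1}\ad\Phi'(x_i)$ of $\B'$ commute. At $m$ they are linearly independent, because $\fa\cap\fr=0$. By the formal Frobenius theorem there are $y_j\in\B'$ with $\partial_iy_j=\delta_{ij}$ modulo $\hbar$. By the Poincar\'e lemma we can correct them order by order so that this holds exactly. After averaging, the $y_j$ are $R$-invariant and so commute with $\Phi'(\fr)$. Taking commutators with $y_j$ shows that $\ker\Phi'\subset S(\fa)\otimes U_\hbar(\fr)$ is stable under $\partial/\partial x_j$. Hence
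\[
\ker\Phi'=S(\fa)\otimes\ker\bigl(\Phi'|_{U_\hbar(\fr)}\bigr).
\]
Apply Lemma~\ref{lem:slice}. Both $K$ and $\iota^{-1}(\bA(V)\otimes S(\fa)\otimes I_{\phi(\lambda)}(\tO_R))$ are obtained by setting $\hbar=1$ in kernels of graded maps to algebras without $\hbar$-torsion, and we have shown that these kernels agree. This proves (2). The same computation modulo $\hbar$ shows that $\mu(M)$ and $U^-\cdot(\fa+\cO_R+\fu)$ have the same closure. For general $\eta\in\fa+\cO_R$ we have $\eta+\fu=U\cdot\eta$, and (1) follows.

Let $\A_R$ be the quantization of $X$ with parameter $\phi(\lambda)$. Parabolic induction gives a filtered sheaf of algebras on $H/P$ whose sections over the big cell are $\bA(V)\otimes S(\fa)\otimes\A_R$. Its associated graded is the direct image of the structure sheaf of $H\times^P(\fa\times X\times\fu)$. This variety is proper over $\h$ and its structure sheaf has no higher cohomology (\cite[\S7]{LMM}). So the algebra $\E$ of global sections is a finitely generated $U(\h)$-module with associated variety $H\cdot(\fa+\overline{\cO}_R+\fu)=\overline{\pr(\cO)}$. Moreover, for the maximal ideal $\fm_\nu\subset S(\fa)$ of a point $\nu$, the kernel of $U(\h)\to\E/\fm_\nu\E$ is $\Ind_\fl^\h J_\nu$.

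By (2), the algebra $B=U(\h)/K$ embeds into $\E$. This gives one inclusion in (3). The other holds because $\gr K$ vanishes on $\pr(\cO)$.

Let $Q\subset B$ be a primitive ideal and $\mathfrak{n}\subset Z(\h)$ the maximal ideal which it contains. The Artin--Rees lemma for central ideals gives $B\cap\mathfrak{n}^k\E\subset Q$ for large $k$. Now $Z(\h)$ acts on $\E$ through the finite map $Z(\h)\to S(\fa)$, so $\mathfrak{n}^k\E$ contains a finite product of ideals $\fm_\nu\E$. As $Q$ is prime, it contains one of the ideals $B\cap\fm_\nu\E$. This proves (4).
\end{proof}

\section{The Harish-Chandra isomorphism}\label{sec:HC}

Let $C$ be the integral closure of $\mu^*\C[\h]^H$ in the function field of $M$. It is a subalgebra of $\C[M]^H$. The following result holds for every conical, generically symplectic, normal affine Hamiltonian variety.

\begin{thm}[{\cite[\S1.2]{Los09}}]\label{thm:losev}
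There is a subgroup $W_M$ of $N_W(\fa)/Z_W(\fa)$ such that $\Spec C\simeq\fa^*/W_M$ over $\ft^*/W$. The morphism $M\git H\to\Spec C$ is surjective and its fibers are equidimensional.
\end{thm}

We show that this description survives quantization.

\begin{thm}\label{thm:HC}
For every $\lambda$, the center of $\A_\lambda^H$ is isomorphic to $\C[\fa^*]^{W_M}$ as a filtered algebra. For $z\in Z(\h)=\C[\ft^*]^W$, the element $\Phi(z)$ corresponds to the polynomial $\nu\mapsto z(\gamma+\nu)$.
\end{thm}

In particular, if $\C[M]^H$ is Poisson commutative, then $\A_\lambda^H\simeq\C[\fa^*]^{W_M}$.

We regard the commuting elements $\hat\nu(x)=\Phi'(x)\in\B$, $x\in\fa$, as a point $\hat\nu$ of $\fa^*$ with coordinates in $\B$. By Section~\ref{subsec:kernel} they are central in the closure of $\Phi(U_\hbar(\h))$. So they commute with $\Phi(\h)$ and with all $\h$-invariant elements of $\B$. Furthermore,
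\begin{equation}\label{eq:center}
\Phi(z)=z(\hat\nu+\hbar\gamma),\qquad z\in\C[\ft^*]^W.
\end{equation}
Our task is to show that $c(\hat\nu)$ lies in $\A_{\lambda,\hbar}$ for all $c\in\C[\fa^*]^{W_M}$. The key point is the following semisimplicity property.

\begin{lem}\label{lem:ss}
Let $F\subset\A_{\lambda,\hbar}$ be a finite-dimensional $H$-submodule, $x\in\fa$, and $p$ the minimal polynomial of $x$ on $F$. Then $p(\partial)F=0$, where $\partial=\hbar^{-1}\ad\hat\nu(x)$.
\end{lem}

\begin{proof}
Since $\partial$ commutes with the action of $\h$, the space $F'=p(\partial)F$ is $\h$-stable. Let $\varepsilon:\B\to\B'$ take the constant term of the Weyl symbol in $V$. It vanishes on the image of $\ad\omega_V(x)$. So
\[
\partial\circ\varepsilon=\varepsilon\circ\partial=\varepsilon\circ\hbar^{-1}\ad\Phi(x),
\]
and $\varepsilon(F')=0$. Suppose $F'\neq0$, and let $k$ be maximal with $F'\subset\hbar^k\B$. The reduction of $\hbar^{-k}F'$ is a nonzero $\h$-stable space of formal functions which vanish on $\Spec\bar\B'$. The vector fields from $\fu+\fu^-$ span the normal directions to this subscheme. Hence these functions vanish along it to infinite order, a contradiction.
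\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HC}]
Choose homogeneous $z_1,\dots,z_r\in\C[\ft^*]^W$ which are algebraically independent on $\fa^*$. Choose a homogeneous $f\in\C[\ft^*]^W$, nonzero on $\fa^*$, such that on $\fa^*_f$ the $z_i$ are \'etale coordinates and no root outside $\fl$ vanishes. Then $W_M$ acts freely on $\fa^*_f$. We take $m$ with $f(\xi)\neq0$. The reduction of $\hat\nu$ and a local lift of $M\to\Spec C$ at $m$ are dominant maps to $\fa^*$ with the same image in $\ft^*/W$. After conjugating $W_M$, we may assume that they agree. Write $\widehat\A$ for the $\hbar$-adic completion of $\A_{\lambda,\hbar}$, and use the subscript $f$ for microlocalization.

{\it Step 1: algebraicity.} Let $\fa'\subset\fa^*$ be a $W_M$-stable affine open set which contains $\xi$ and on which $W_M$ acts freely. The variety $M'=M\times_{\Spec C}\fa'$ is \'etale over $M$. It is irreducible because $C$ is integrally closed in $\C(M)$. Lemma~\ref{lem:etale} extends $\widehat\A$ to a quantization $\A'$ of $M'$ with an action of $W_M$, and $\A'_f$ embeds into $\B$. The homomorphism
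\[
\C[t_1,\dots,t_r][[\hbar]]\to\C[\fa'_f][[\hbar]],\qquad t_i\mapsto z_i(\,\cdot+\hbar\gamma),
\]
is \'etale modulo $\hbar$. So $t_i\mapsto\Phi(z_i)$ extends to a homomorphism $\C[\fa'_f][[\hbar]]\to\A'_f$ lifting the projection $M'\to\fa'$. By uniqueness and \eqref{eq:center}, it is evaluation at $\hat\nu$. Thus $\hat\nu$ has coordinates in $\A'_f$.

Let $\hat\nu'$ be the image of $\hat\nu$ under an element of $W_M$ acting on $\A'_f$. It is $\h$-invariant, so the coordinates of $\hat\nu$ and $\hat\nu'$ generate a commutative domain. Both points satisfy \eqref{eq:center}. Hence $\hat\nu'+\hbar\gamma=w(\hat\nu+\hbar\gamma)$ for some $w\in W$. Reducing modulo $\hbar$, we see that $w$ preserves $\fa^*$ and induces the corresponding element of $W_M$. Since $\gamma\perp\fa^*$, it follows that $\hat\nu'=w\hat\nu$ and $w\gamma=\gamma$. Therefore $c(\hat\nu)\in\widehat\A_f$ for $c\in\C[\fa^*]^{W_M}$, and each polynomial $z(\,\cdot+\hbar\gamma)$ is $W_M$-invariant.

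{\it Step 2: the unramified locus.} We show that $\hat\nu(x)\in\A'$ for $x\in\fa$. Suppose that $\hat\nu(x)=b+\hbar^kg$ with $b\in\A'$, $g\in\A'_f$ and $k\geq1$. This holds for $k=1$, and it suffices to show that $\bar g$ is regular on $M'$. As $\hat\nu(x)$ is $\h$-invariant, $\bar g$ is invariant modulo $\C[M']$. After changing $b$, we may assume that $\bar g$ is invariant. Then $\delta=\{\bar g,\cdot\}$ commutes with the reduction $\bar\partial$ of $\partial=\hbar^{-1}\ad\hat\nu(x)$.

Let $a\in F$ and $p$ be as in Lemma~\ref{lem:ss}. We have $\hbar^{-1}\ad b\equiv\partial-\hbar^k\delta$ modulo $\hbar^{k+1}$, and so
\[
p(\hbar^{-1}\ad b)\,a\equiv-\hbar^k\,p'(\bar\partial)\,\delta\bar a\pmod{\hbar^{k+1}}.
\]
The left hand side lies in $\A'$. Hence $p'(\bar\partial)\delta\bar a$ is regular. Now $\bar\partial$ preserves $\C[M']$, we have $p(\bar\partial)\delta\bar a=0$, and $p'$ is invertible modulo $p$ because $x$ is semisimple. So $\{\bar g,\bar a\}$ is regular for all $\bar a\in\C[M]$. Since $M'$ is \'etale over $M$ and symplectic in codimension one, $d\bar g$ has no poles. By normality, $\bar g$ is regular.

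Taking $W_M$-invariants and varying $\fa'$, we conclude that $c(\hat\nu)$ is regular over the image of the locus where $W_M$ acts freely.

{\it Step 3: the reflection hyperplanes.} Let $\fa_1\subset\fa^*$ be a hyperplane fixed by a nontrivial element of $W_M$. This element is an orthogonal reflection. Near the generic point of $\fa_1$, the orthogonal projection to $\fa_1$ and the squared norm are \'etale coordinates on $\fa^*/W_M$. Both are invariant under the stabilizer of this point in $W$. So $\fa^*/W_M\to\ft^*/W$ is unramified there. We can thus choose $z'_1,\dots,z'_r\in\C[\ft^*]^W$ which are \'etale coordinates on an affine neighborhood $\Omega\subset\fa^*/W_M$ of this point.

By Step 1 the polynomials $z'_i(\,\cdot+\hbar\gamma)$ lie in $\C[\Omega][\hbar]$. Lemma~\ref{lem:etale} gives a homomorphism from $\C[\Omega][[\hbar]]$ to the quantization of the preimage of $\Omega$ in $M$ which sends them to the $\Phi(z_i')$. By uniqueness it agrees with $c\mapsto c(\hat\nu)$ where $f\neq0$. So $c(\hat\nu)$ is regular over $\Omega$.

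{\it Step 4: conclusion.} We have shown that $c(\hat\nu)$ is regular over an open subset of $\Spec C$ whose complement has codimension at least two. By Theorem~\ref{thm:losev}, the same bound holds for the preimage of this complement in the normal variety $M\git H$. Write $c(\hat\nu)=b+\hbar^kg$ with $b\in\widehat\A$. As in Step 2 we may take $\bar g$ invariant, and then it is regular. By induction on $k$, we get $c(\hat\nu)\in\widehat\A$.

The equations defining $\hat\nu$ in Step 1 are homogeneous. So $c(\hat\nu)$ is homogeneous if $c$ is, and it lies in $\A_{\lambda,\hbar}$. Setting $\hbar=1$, we obtain a filtered homomorphism from $\C[\fa^*]^{W_M}$ to the center of $\A_\lambda^H$. Its associated graded is the inclusion $C\subset\C[M]^H$.

It remains to see that $C$ is the whole Poisson center of $\C[M]^H$. For general $m$, the strongly \'etale map \eqref{eq:luna} and \eqref{eq:noinv} show that $M\git H$ is smooth at the image of $m$, with cotangent space $(E^R)^*\simeq((\h m)^\perp)^R$. The radical of the symplectic form on this space is $\fa m$. So the Poisson structure of $M\git H$ has generic corank $\dim\fa$, and a Poisson central element is algebraic over $C$. It therefore lies in the fraction field of $C$. Since $M\to\Spec C$ is surjective and $C$ is normal, it lies in $C$.
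\end{proof}

\section{Branching laws for unipotent representations}\label{sec:branch}

Let $G_\R$ be a connected semisimple Lie group with finite center and $H_\R$ a closed connected subgroup, with complexified Lie algebras $\g$ and $\h$. We choose a Cartan involution $\theta$ which preserves $H_\R$. By a {\it constituent} of the restriction of a unitary representation we mean any point in its support in the unitary dual of $H_\R$. Write $\rho$ for the half sum of positive roots of $\h$.

\subsection{The constituents}

\begin{thm}\label{thm:branch}
Let $\pi$ be an irreducible unitary representation of $G_\R$ which is annihilated by $I_\lambda(\tO)$, and let $\tau$ be a constituent of $\pi|_{H_\R}$.
\begin{enumerate}
\item The representation $\tau$ is annihilated by $\Ind_\fl^\h J_\nu$ for some $\nu\in\fa^*$, and so has infinitesimal character $\gamma+\nu$. If the annihilator of $\pi$ equals $I_\lambda(\tO)$, the infinitesimal characters of the constituents are Zariski dense in the image of $\gamma+\fa^*$ in $\ft^*/W$.
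\item Suppose that $\gamma$ is real, and that for all roots $\alpha$ of $\h$ outside $\fl$
\begin{equation}\label{eq:regular}
|\langle\nu,\alpha\rangle|>2(|\gamma|+|\rho|)\,|\alpha|.
\end{equation}
Then a conjugate of $\fl$ is the complexified Lie algebra of a subgroup $L_\R\subset H_\R$, and $\tau$ is obtained from an irreducible unitary representation $\tau_L$ of $L_\R$ by cohomological induction in the good range followed by unitary parabolic induction. Up to a character, $\tau_L$ is annihilated by $J_\nu$.
\end{enumerate}
\end{thm}

For unipotent $\pi$ we have $\lambda=0$ and $\phi(\lambda)=0$. Then $\gamma$ is real (\cite[\S8]{LMM}), and $\tau_L$ is unipotent up to a character.

\begin{rem}\label{rem:limits}
Near the root hyperplanes we obtain only statement (1). In particular, we do not exclude complementary series there. We also do not prove that $I_0(\tO_R)$ is special unipotent when $I_0(\tO)$ is. Both points would be needed for Clozel's conjecture over $\R$.
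\end{rem}

\subsection{Minimal representations}
Let $\g$ be simple and not of type $A$, and let $\cO$ be the minimal orbit. Then $I_0(\cO)$ is the Joseph ideal. Suppose that $\h=\g^\sigma$ for an involution $\sigma$.

\begin{cor}\label{cor:min}
Let $\pi$ be a unitary minimal representation of $G_\R$.
\begin{enumerate}
\item If $(x,\sigma x)=0$ for all $x\in\cO$, then $\fa=0$ and every constituent of $\pi|_{H_\R}$ is unipotent.
\item Otherwise $\cO_R=0$, and $\fa$ is spanned by the coroot of a long root whose root space lies in $\g^{-\sigma}$. Every constituent has infinitesimal character in $\rho_\fl+\fa^*$. Outside a bounded set of infinitesimal characters, it is either a module $A_\fq(\lambda')$ or unitarily induced from a finite-dimensional representation of a parabolic subgroup. In both cases the Levi subalgebra is $\fl$.
\end{enumerate}
\end{cor}

For example, let $(\g,\h)=(\mathfrak{e}_7,\mathfrak{sl}_8)$. Then $\g^{-\sigma}=\bigwedge^4\C^8$, so $\fa^*$ is spanned by the fourth fundamental weight $\mu_4$. This agrees with the decomposition $\bigoplus_{k\geq0}A_{\fq(4)}((k-2)\mu_4)$ found in \cite{MO} for $(\mathfrak{e}_{7(-25)},\mathfrak{su}(6,2))$. The corollary also covers the real forms for which the spectrum is continuous.

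\subsection{Proofs}
We normalize Lie algebra homology so that it preserves infinitesimal characters.

\begin{lem}\label{lem:homology}
Let $\fl_1+\fu_1$ be a parabolic subalgebra of a reductive Lie algebra $\h_1$, and $J\subset U(\fl_1)$ an ideal with infinitesimal character $\Lambda$. Suppose that $\langle\Lambda,\alpha^\vee\rangle\notin\mathbb{Z}_{\geq0}$ for all roots $\alpha$ of $\fu_1$. If an $\h_1$-module $Y$ is annihilated by $\Ind_{\fl_1}^{\h_1}J$, then $J$ annihilates the $\Lambda$-primary component of $H_*(\fu_1,Y)$.
\end{lem}

\begin{proof}
Consider the sheaf $\D$ on the partial flag variety whose sections over the big cell are the Weyl algebra tensored with the central reduction of $U(\fl_1)$ at $\Lambda$. Under our assumption, $\Gamma(\D)$ is the central reduction of $U(\h_1)$ and $\Gamma$ is an equivalence of module categories (\cite{BaKr}). The sheaf of ideals $\mathcal{J}\subset\D$ defined by $J$ is therefore generated by its global sections, which form the image of $\Ind J$. So $\mathcal{J}$ annihilates the localization of $Y$. The derived fiber of this localization at the base point is the $\Lambda$-primary component of $H_*(\fu_1,Y)$.
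\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
An element $u\in U(\h)$ annihilates a unitary representation of $H_\R$ if and only if $u*\varphi$ acts by zero for all $\varphi\in C_c^\infty(H_\R)$. So the annihilator of $\pi$ in $U(\h)$ is the intersection of the annihilators of the constituents. Now (1) follows from Theorem~\ref{thm:main}\,(2) and (4).

For (2), put $c=|\gamma|+|\rho|$. The Langlands parameter of $\tau$ lives on a $\theta$-stable Cartan subalgebra and gives a representative $\Lambda$ of its infinitesimal character. After conjugating $\fl$, $\gamma$ and $\nu$, we may assume that this Cartan subalgebra is $\ft$ and that $\Lambda=\gamma+\nu$. The component of $\Lambda$ on $\ft^\theta$ is real. The real part $\beta$ of its component on $\ft^{-\theta}$ satisfies $|\beta|\leq|\rho|$, because $\tau$ has bounded matrix coefficients (\cite[Chapter IV, \S5]{BW}).

Thus $\Lambda_0=\Lambda-\beta$ takes imaginary values on the real form of $\ft$, and $|\Lambda_0-\nu|\leq c$. By \eqref{eq:regular}, the roots of $\fl$ are exactly those with $|\langle\Lambda_0,\alpha\rangle|\leq c|\alpha|$. This set is stable under complex conjugation, and hence under $\theta$. So $\fl$ is the complexified Lie algebra of the $\theta$-stable group $L_\R=Z_{H_\R}(\mathfrak{z}(\fl))$.

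Since $\gamma$ is real, $\Imag\Lambda=\Imag\nu$. Its centralizer $\h_1\supset\fl$ is the Levi factor of a real parabolic subalgebra $\h_1+\mathfrak{n}$. By the reduction to real infinitesimal character (\cite[Theorem 16.10]{Kna}), $\tau$ is unitarily induced from an irreducible unitary representation $\tau_1$ of the corresponding Levi subgroup.

For a root $\alpha$ of $\h_1$ outside $\fl$, the numbers $\langle\nu,\alpha\rangle$, $\langle\Lambda_0,\alpha\rangle$ and $\langle\Lambda,\alpha\rangle$ are real, nonzero and of the same sign. The positive ones define a $\theta$-stable parabolic subalgebra $\fq=\fl+\fu_1$ of $\h_1$. The standard module of $\tau_1$ is cohomologically induced from $\fq$ in the good range (\cite[Chapter XI]{KnVo}). In this range induction is exact and preserves irreducibility (\cite[Chapter VIII]{KnVo}). So $\tau_1$ is induced from an irreducible module $\tau_L$, which is unitary by \cite[Theorem 1.3]{Vog}.

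By Frobenius reciprocity, $\tau_1$ is a quotient of $H_0(\mathfrak{n},\tau)$. The values of $\Lambda$ on the coroots of $\mathfrak{n}$ are not real. Lemma~\ref{lem:homology} and induction in stages show that $\tau_1$ is annihilated by $\Ind_\fl^{\h_1}J_\nu$. Up to the usual $\rho$-shift, $\tau_L$ occurs in the $\Lambda$-primary component of $H_*(\fu_1^-,\tau_1)$ (\cite[Chapter VIII]{KnVo}). As $\Lambda$ is negative on the roots of $\fu_1^-$, a second application of Lemma~\ref{lem:homology} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:min}]
We have $\pr(x)=\frac12(x+\sigma x)$. In case (1) the Killing form vanishes on $\pr(\cO)$, and hence on $\fa$ by Theorem~\ref{thm:main}\,(1). So $\fa=0$, and every constituent is annihilated by the maximal ideal $I_0(\tO_R)$.

In case (2) we use an argument from the study of projections of minimal orbits (cf.\ \cite{Pan}). For general $x\in\cO$ the elements $x$ and $\sigma x$ generate a long root subalgebra $\mathfrak{sl}_2$, whose $\sigma$-fixed line is spanned by $\pr(x)$. So $\pr(x)$ is a multiple of a long coroot, and the corresponding root vectors lie in $\g^{-\sigma}$. By Theorem~\ref{thm:main}\,(1) we get $\cO_R=0$ and $\dim\fa=1$. Hence \eqref{eq:regular} holds outside a bounded set, and there $\tau_L$ is finite-dimensional. If $\Imag\nu=0$, only cohomological induction occurs in Theorem~\ref{thm:branch}\,(2). Otherwise $\h_1=\fl$, and only real parabolic induction occurs.
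\end{proof}

\end{document}
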